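\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\ra}{\rightarrow}
\nc{\fg}{\mathfrak{g}}
\nc{\fh}{\mathfrak{h}}
\nc{\fu}{\mathfrak{u}}
\nc{\fk}{\mathfrak{k}}
\nc{\gl}{\mathfrak{gl}}
\nc{\hfg}{\widehat{\fg}}
\nc{\hfh}{\widehat{\fh}}
\nc{\bC}{\mathbb{C}}
\nc{\bH}{\mathbb{H}}
\nc{\bK}{\mathbb{K}}
\nc{\bP}{\mathbb{P}}
\nc{\bV}{\mathbb{V}}
\nc{\cA}{\mathcal{A}}
\nc{\cB}{\mathcal{B}}
\nc{\cC}{\mathcal{C}}
\nc{\cD}{\mathcal{D}}
\nc{\cH}{\mathcal{H}}
\nc{\cI}{\mathcal{I}}
\nc{\cK}{\mathcal{K}}
\nc{\cL}{\mathcal{L}}
\nc{\cN}{\mathcal{N}}
\nc{\cO}{\mathcal{O}}
\nc{\GL}{\mathrm{GL}}
\nc{\Gr}{\mathrm{Gr}}
\nc{\Ind}{\mathrm{Ind}}
\nc{\End}{\mathrm{End}}
\nc{\Sym}{\mathrm{Sym}}
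\nc{\crit}{\mathrm{crit}}
\nc{\Res}{\operatorname{Res}}
\nc{\Irr}{\operatorname{Irr}}
\nc{\cdet}{\operatorname{cdet}}
\nc{\tr}{\operatorname{tr}}
\nc{\pr}{\operatorname{pr}}
\nc{\ord}{\operatorname{ord}}
\nc{\sgn}{\operatorname{sgn}}
\nc{\Det}{\mathrm{det}}
\nc{\Wedge}{{\textstyle\bigwedge}}
\nc{\bb}{[\![t]\!]}
\nc{\pp}{(\!(t)\!)}
\nc{\zz}{(\!(z)\!)}

\begin{document}
\title{Newforms at the critical level and the Artin conductor of an oper}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be a $\GL_n$-oper on the punctured disk, with an arbitrary singularity, and let $\sigma$ be its underlying connection. We prove the analogue of the newform theorem of Jacquet, Piatetski-Shapiro and Shalika for the category of critical level $\widehat{\gl}_n$-modules with central character $\chi$. Namely, this category has a nonzero object integrable for the mirabolic congruence subgroup of level $c$ if and only if $c$ is at least the Artin conductor of $\sigma$. When $c$ equals the conductor, such objects form a copy of the category of vector spaces. We also determine the categories of oldforms at all higher levels. These results follow from an equivalence, valid over the whole space of opers, between $\GL_{n-1}\bb$-integrable modules and equivariant modules over the Clifford algebra of a differential operator.
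\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Frenkel and Gaitsgory \cite{FG1} proposed that the local Langlands correspondence attaches to a connection $\sigma$ on the punctured disk the category of critical level Kac-Moody modules whose central character is an oper structure on $\sigma$. For irregular $\sigma$, a basic problem is to match the ramification of this category with that of $\sigma$. Kamgarpour \cite{Kam1} computed the higher residue of the opers which support modules induced from jet algebras. Chen and Kamgarpour \cite{CK} conjectured that the depth of the category is the slope of $\sigma$, and Yang \cite{Yang} proved this. Yi \cite{Yi} identified the connections arising from toral supercuspidal types. For $\GL_n$, Kamgarpour \cite{Kam2} also introduced the conductor of the category and bounded it from below by the irregularity of $\sigma$.

In the arithmetic theory, the conductor does more than measure ramification: it singles out one vector in each generic representation, the newform. In this paper we establish the geometric theory of newforms for every $\GL_n$-oper. We compute the conductor exactly, prove that the newform exists and is unique, and describe all oldforms together with their extensions. No hypothesis is made on the slopes or the formal monodromy of $\sigma$, nor on the choice of oper.

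\ssec{Recollections on newforms and opers}

\sssec{Newforms for $p$-adic groups}
Let $\pi$ be an irreducible generic representation of $\GL_n$ over a non-archimedean local field, and let $a$ be the Artin conductor of its Langlands parameter. Consider the invertible integral matrices whose last row is congruent to $(0,\dots,0,1)$ modulo the $c^{\mathrm{th}}$ power of the maximal ideal. By \cite{JPSS}, the space of vectors of $\pi$ fixed by this group is zero for $c<a$ and is a line for $c=a$. Reeder \cite{Reeder} showed that its dimension is $\binom{c-a+n-1}{n-1}$ for all $c\geq a$.

\sssec{Notation}
Fix $n\geq 2$ and put $m=n-1$. Let $\fg=\gl_n$ and let
\[
\kappa(X,Y)=-n\tr(XY)+\tr(X)\tr(Y)
\]
be the critical level. We write $X[r]=X\otimes t^r$ and $X(z)=\sum_r X[r]z^{-r-1}$. The affine algebra $\hfg$ has the bracket $[X[r],Y[s]]=[X,Y][r+s]+r\delta_{r,-s}\kappa(X,Y)$. All modules over affine algebras are smooth, and all categories are abelian.

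Let $H=\GL_m$ be the upper left block of $\GL_n$, with Lie algebra $\fh$. Put $\fh_-=t^{-1}\fh[t^{-1}]$, and define $\fg_-$ likewise. Representations of $H$ are rational, but may be infinite dimensional. We write $V$ for the standard representation and $V_\mu$ for the irreducible one of highest weight $\mu=(\mu_1\geq\dots\geq\mu_m)$. The matrices
\[
x_i=E_{in},\qquad y_i=E_{ni},\qquad 1\leq i\leq m,
\]
span abelian subalgebras $\fu\simeq V$ and $\fu^-\simeq V^*$ of $\fg$. Finally, $1_m\in\fh$ and $1_n\in\fg$ are the identity matrices.

\sssec{The Feigin-Frenkel Isomorphism for $\gl_n$}\label{sss:FF}
Identify the vacuum module $\bV_\crit$ of $\hfg$ with $U(\fg_-)$. Adjoin to this algebra an element $\tau$ with $[\tau,X[r]]=-rX[r-1]$. Define $s_0=1,s_1,\dots,s_n\in\bV_\crit$ by
\begin{equation}\label{eq:cdet}
\cdet\big(\delta_{ij}\tau+E_{ij}[-1]\big)=\sum_{k=0}^n\tau^{n-k}s_k,
\end{equation}
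where $\cdet(M)=\sum_w\sgn(w)M_{w(1)1}\cdots M_{w(n)n}$. By \cite{CT,CM}, the vectors $s_k$ are annihilated by $\fg\bb$, and the Feigin-Frenkel Isomorphism \cite{FF} attaches to a central character $\chi$ the oper
\begin{equation}\label{eq:D}
D=\sum_{k=0}^n\partial_t^{\,n-k}\circ s_k(t).
\end{equation}
Here $s_k(t)\in\bC\pp$ is the value of $\chi$ on the central field $s_k(z)$. Every monic differential operator of order $n$ arises from a unique $\chi$. We let $\cC_\chi$ denote the category of $\hfg$-modules with central character $\chi$.

\sssec{The Artin conductor}
Let $\sigma$ be the rank $n$ connection defined by the equation $Df=0$. The spaces of horizontal sections $H^0(\sigma)$ and $H^0(\sigma^*)$ are the kernels on $\bC\pp$ of $D$ and of its adjoint $D^*$. The irregularity $\Irr(\sigma)$ is the analogue of the Swan conductor, and the \emph{Artin conductor} of $\sigma$ is
\[
a(\sigma)=\Irr(\sigma)+n-\dim H^0(\sigma).
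\]
Other sign conventions in \S\ref{sss:FF} replace $\sigma$ by $\sigma^*$, which does not change this number.

\ssec{The newform theorem}

\sssec{}
For $c\geq0$, let $K_c\subset\GL_n\bb$ be the subgroup of matrices with last row congruent to $(0,\dots,0,1)$ modulo $t^c$. Let $\cC_\chi^{K_c}\subset\cC_\chi$ be the full subcategory of $K_c$-integrable modules. Consider the finite dimensional algebra with $H$-action
\[
\Wedge_\sigma:=\Wedge\big(V\otimes H^0(\sigma)\ \oplus\ V^*\otimes H^0(\sigma^*)\big).
\]
The following is our main result.

\begin{thm}\label{t:main}
Let $\chi$ be any oper and let $\sigma$ be its underlying connection.
\begin{enumerate}
\item[(i)] The category $\cC_\chi^{K_c}$ is nonzero if and only if $c\geq a(\sigma)$.
\item[(ii)] If $c=a(\sigma)$, then $\cC_\chi^{K_c}$ is equivalent to the category of vector spaces.
\item[(iii)] For every $c$, the category $\cC_\chi^{K_c}$ is equivalent to the category of $H$-equivariant $\Wedge_\sigma$-modules all of whose $H$-constituents $V_\mu$ satisfy
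\begin{equation}\label{eq:window}
0\geq\mu_1\geq\dots\geq\mu_m\geq a(\sigma)-c.
\end{equation}
In particular, for $c\geq a(\sigma)$ it has exactly $\binom{c-a(\sigma)+n-1}{n-1}$ irreducible objects.
\end{enumerate}
\end{thm}

\sssec{}
Thus the categories $\cC_\chi^{K_c}$ depend only on $\sigma$, as the proposal of \cite{FG1} requires. If $\sigma$ is irreducible, they are semisimple and the conductor is $\Irr(\sigma)+n$. For $c=0$, the theorem says that spherical modules exist precisely when $\sigma$ is trivial, and that there is then only one irreducible spherical module. This case is due to Frenkel and Gaitsgory \cite{FG2}.

\ssec{The Clifford algebra of an oper}

\sssec{Clifford modules}
All the groups $K_c$ contain $H\bb$. We will describe every $H\bb$-integrable $\hfg$-module, without fixing the central character. By a \emph{Clifford module} we mean an $H$-module $S$ equipped with fields
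\[
\theta_i(z),\ \theta_i^*(z),\ s_k(z):\ S\ra S\zz,\qquad 1\leq i\leq m,\quad 1\leq k\leq n,
\]
subject to the following conditions. The $\theta_i$ transform under $H$ as the standard basis of $V$, and the $\theta_i^*$ as the dual basis. The $s_k$ are $H$-invariant and commute with all the fields. Finally, writing $\theta_i(f)=\Res f(z)\theta_i(z)\,dz$ for $f\in\bC\pp$, we have the anticommutation relations
\begin{equation}\label{eq:Clifford}
\{\theta_i(f),\theta_j(g)\}=\{\theta_i^*(f),\theta_j^*(g)\}=0,\qquad
\{\theta_i(f),\theta_j^*(g)\}=\delta_{ij}\Res\, g\,Df\,dt.
\end{equation}
Here $D$ is given by \eqref{eq:D}, now with operator valued coefficients.

\begin{thm}\label{t:Clifford}
The category of $H\bb$-integrable $\hfg$-modules is equivalent to the category of Clifford modules. The equivalence matches the central fields $s_k(z)$ on the two sides.
\end{thm}

\sssec{}
For a fixed oper, the radical of the form in \eqref{eq:Clifford} is given by the solutions of $D$ and $D^*$. This leads to the following description.

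\begin{cor}\label{c:fibre}
The category of $H\bb$-integrable objects of $\cC_\chi$ is equivalent to the category of $H$-equivariant $\Wedge_\sigma$-modules.
\end{cor}

\sssec{}
To prove Theorem \ref{t:Clifford}, we restrict to the affine algebra $\hfh$ of $\fh$. Its level is one unit below the critical level of $\fh$, and its $H\bb$-integrable modules are semisimple. We factor the currents $x_i(z)$ and $y_i(z)$ into fields of the chiral Hecke algebra of Beilinson and Drinfeld and fields acting on the multiplicity spaces. The latter are the fermions $\theta_i(z)$ and $\theta_i^*(z)$. In Theorem \ref{t:main}, the conductor then appears as the index of $D$ between two lattices.

\sssec{Related work}
For $n=2$, the construction of critical level modules from fermions with central anticommutator goes back to Adamovi\'c \cite{Ada}. Creutzig, Dai and Song \cite{CDS} prove an equivalence of this kind for subregular $W$-algebras, where the group in the role of $H$ is $\GL_1$, and with the centre acting by zero. They conjecture isomorphisms of vertex algebras for $\GL_m$, and raise the problem of nonzero central characters. Corollary \ref{c:VA} below, specialized to $s_1=\dots=s_n=0$, gives an isomorphism of the shape they predict for the affine algebra.

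When $\sigma$ is trivial, $\Wedge_\sigma$ is the exterior algebra appearing in the description of $H\bb$-equivariant sheaves on the affine Grassmannian of $\GL_n$ by Braverman, Finkelberg, Ginzburg and Travkin \cite{BFGT}. One may view Corollary \ref{c:fibre} as a wildly ramified counterpart of their theorem. The use of Fock modules to compute local invariants of a connection is familiar from the theory of $\varepsilon$-factors of Beilinson, Bloch and Esnault \cite{BBE}.

\section{The chiral Hecke algebra of $\GL_{n-1}$}

The restriction of $\kappa$ to $\fh$ is the critical level of $\fh$ minus the trace form. Throughout, $\hfh\subset\hfg$ is taken at this level. We use \cite{FBZ} for standard facts on vertex algebras.

\ssec{Weyl modules}

\sssec{}
For an $H$-module $E$, let $\bV(E)=\Ind_{\fh\bb}^{\hfh}(E)$. Let $\pr:\bV(E)\ra E$ be the projection with kernel $\fh_-\bV(E)$. The \emph{top} of an $\hfh$-module is its subspace of $t\fh\bb$-invariants. The Sugawara operator $L_0$ acts on $V_\mu\subset\bV(V_\mu)$ by
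\begin{equation}\label{eq:h}
h_\mu=-\tfrac12(\mu,\mu+2\rho),\qquad 2\rho=(m-1,m-3,\dots,1-m).
\end{equation}

\begin{lem}\label{l:Weyl}
The functor $\bV$ is an equivalence from $H$-modules to $H\bb$-integrable $\hfh$-modules. Its inverse sends a module to its top.
\end{lem}

\begin{proof}
Let $\bV'(E)$ be the coinduced module. As a representation of $H\bb$ it is cofree over the first congruence subgroup, so it is injective and has top $E$. It suffices to prove that the canonical map $\bV(E)\ra\bV'(E)$ is bijective for $E=V_\mu$. Indeed, if $M$ is integrable with top $E$, the map $\bV(E)\ra M$ is then injective and splits over $H\bb$. A complement has zero top, and therefore vanishes.

The centre of $\fh$ contributes a nondegenerate Heisenberg algebra, so we may replace $\fh$ by $\mathfrak{sl}_m$. Let the level be $\varkappa-m$, where $\varkappa$ is a variable; our case is $\varkappa=-1$. The functors $\bV$ and $\bV'$ are defined and exact on category $\cO$. Hence the determinant of the canonical map on a given weight space is, up to a nonzero constant, multiplicative in $E$.

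If $E$ is the Verma module of highest weight $\lambda$, this determinant is the Kac-Kazhdan determinant \cite{KK} of the affine Verma module $M(\lambda)$, with the factors coming from finite roots removed. Its factors vanishing at $\varkappa=-1$ are
\[
(\lambda+\rho,\alpha)+r\varkappa-j,\qquad \alpha\ \textrm{a root},\quad r,j\geq1,\quad r+j=(\lambda+\rho,\alpha).
\]
The exponents of such a factor on the various weight spaces are the coefficients of $q^{rj}\operatorname{ch}M(\lambda-j\alpha)$, where $q$ records the degree. By Weyl's character formula, the orders of vanishing for $E=V_\mu$ are the coefficients of
\[
\sum_{\alpha>0}\ \sum_{\substack{r,j\geq1\\ r+j=(\mu+\rho,\alpha)}}q^{rj}\sum_{w}\sgn(w)\operatorname{ch}M\big(w\cdot(\mu-j\alpha)\big).
\]
The reflection in $\alpha$ takes $\mu-j\alpha$ to $\mu-r\alpha$ under the dot action. Thus exchanging $r$ and $j$ changes the sign of the inner sum, and the whole expression is zero.
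\end{proof}

\ssec{Recollections on the chiral Hecke algebra}

\sssec{}
We recall a construction of Beilinson and Drinfeld, which applies to a reductive group and an integral level below the critical one; see \cite[Introduction]{Bei}, \cite[\S 20.5]{FBZ} and \cite[\S 4.1]{Sha}. Let $\Gr$ be the affine Grassmannian of $H$, and let $\cL$ be the factorizable super line bundle of level $\kappa$ on it. Identify the Langlands dual group of $H$ with $H$. The geometric Satake equivalence \cite{MV} attaches to an $H$-module $E$ a semisimple right $\cD$-module $\cI_E$ on $\Gr$. Put
\[
\bH(E)=\Gamma(\Gr,\cI_E\otimes\cL).
\]
This is an $H\bb$-integrable $\hfh$-module, and $\bH(\bC)=\bV(\bC)$. The \emph{chiral Hecke algebra} is the vertex superalgebra
\[
\cH=\bigoplus_\mu\bH(V_\mu)\otimes V_\mu^*.
\]
It extends the affine vertex algebra $\bV(\bC)$, each summand has pure parity, and $H$ acts by automorphisms through the factors $V_\mu^*$.

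Since $\bH(E)=(\cH\otimes E)^H$, the product of $\cH$ amounts to natural maps
\[
Y_{E,F}(z):\bH(E)\otimes\bH(F)\ra\bH(E\otimes F)\zz .
\]
By definition, the corresponding chiral operation is obtained by taking $\cL$-twisted global sections of the surjection
\begin{equation}\label{eq:fusion}
j_*j^*(\cI_E\boxtimes\cI_F)\ra\Delta_*\cI_{E\otimes F}
\end{equation}
of $\cD$-modules on the Beilinson-Drinfeld Grassmannian over $\mathbb{A}^2$, whose kernel is the fusion product. Here $\Delta$ is the diagonal and $j$ is its complement.

\sssec{}
For submodules $P\subset\bH(E)$ and $P'\subset\bH(F)$, let $P\cdot P'\subset\bH(E\otimes F)$ be the span of the coefficients of $Y_{E,F}(z)(P\otimes P')$. It is again a submodule. Call $P$ \emph{full} if $\bH(f)P\neq0$ for every nonzero map of $H$-modules $f:E\ra E'$. Equivalently, $P$ generates the twisted $\cD$-module $\cI_E\otimes\cL$.

\begin{lem}\label{l:full}
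\begin{enumerate}
\item[(i)] If $P$ and $P'$ are full, then so is $P\cdot P'$.
\item[(ii)] For a suitable identification of the dual group with $H$, we have $\bH(V)\simeq\bV(V)$ and $\bH(\Det^{-1})\simeq\bV(\Det^{-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
The sections $(z_1-z_2)^k\,p\boxtimes p'$, with $p\in P$, $p'\in P'$ and $k\in\mathbb{Z}$, generate the twist by $\cL$ of the source of \eqref{eq:fusion}. Their images therefore generate the target. This proves (i).

The module $\cI_V$ is the delta module of a closed orbit $\bP^{m-1}\subset\Gr$. On this orbit $\cL$ has degree $m+1$, so $\omega\otimes\cL\simeq\cO(1)$. As $\kappa$ differs from the critical level of $\fh$ by the trace form, the diagonal torus acts on the fibre at $t^{(1,0,\dots,0)}$ with weight $\pm(1,0,\dots,0)$. Thus $\Gamma(\omega\otimes\cL)$ is $V$ or $V^*$. Changing the identification by the inverse transpose if necessary, we may assume it is $V$.

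The normal bundle $\cN$ of the orbit fits into an exact sequence
\[
0\ra\Omega^1\ra\fh_-\otimes\cO\ra\cN\ra0,
\]
and the order filtration on $\cI_V\otimes\cL$ has associated graded $\Sym(\cN)(1)$. By Bott's formula, $\Omega^j(1)$ has no cohomology for $j\geq1$. The Koszul resolution then gives $\Gamma(\Sym(\cN)(1))=\Sym(\fh_-)\otimes V$. Hence $\bV(V)\ra\bH(V)$ is an isomorphism on associated graded spaces, and so is an isomorphism.

Finally, $\cI_{\Det^{-1}}$ is supported at a single central point. So $\bH(\Det^{-1})$ is a spectral flow of $\bV(\bC)$, namely $\bV(\Det^{\pm1})$. By (i), its product with $m$ copies of $\bH(V)$ maps nontrivially to $\bV(\bC)$. The eigenvalue of $1_m$ now determines the sign.
\end{proof}

\ssec{The algebra $\cK$}

\sssec{}
Let $\cK\subset\cH$ be the subalgebra generated by the summands indexed by $\bC$, $V$ and $\Det^{-1}$. Put $\bK(E)=(\cK\otimes E)^H\subset\bH(E)$.

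\begin{prop}\label{p:K}
The translation operator of $\cK$ is the Sugawara operator $L_{-1}$. For every $\mu$, we have $\bK(V_\mu)\simeq\bV(V_\mu)$, and the corresponding summand of $\cK$ has parity $\sum_i\mu_i$.
\end{prop}

\begin{proof}
Let $T$ be the translation operator. The derivation $T-L_{-1}$ commutes with $\hfh$ and $H$, so it is a scalar on each of the three generating summands. It has degree one for loop rotation, so these scalars vanish. Thus $T=L_{-1}$ on $\cK$.

In particular, submodules of the modules $\bK(E)$ are stable under $T$. Their product is therefore associative and commutative, by the associativity, locality and skew-symmetry of $\cK$. We also have the following fact.
\begin{equation}\label{eq:top}
\textrm{The top of $P\cdot P'$ is a quotient of the tensor product of the tops of $P$ and $P'$.}
\end{equation}
To see this, assume that $P$ and $P'$ are irreducible. The commutator and normal ordering formulas show that, modulo $\fh_-$, the module $P\cdot P'$ is spanned by coefficients of products of top vectors. On each isotypic component, $L_0$ allows only one power of $z$ to contribute. This gives \eqref{eq:top}.

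Let $P_r\subset\bK(V^{\otimes r})$ be the product of $r$ copies of $\bK(V)$. It is stable under the symmetric group, and hence under $\End_H(V^{\otimes r})$. Its top $Q_r$ is a quotient of $V^{\otimes r}$. Since $P_r$ is full, the homomorphism
\[
\End_H(V^{\otimes r})\ra\End_{\hfh}(P_r)=\End_H(Q_r)
\]
is injective. Comparing dimensions, we see that it is bijective and that $Q_r\simeq V^{\otimes r}$.

Let $\mu$ be a partition of $r$ with at most $m$ rows. It follows that the image $P_\mu\subset\bK(V_\mu)$ of $P_r$ under a nonzero map $V^{\otimes r}\ra V_\mu$ is independent of the map. Moreover, $P_\mu\simeq\bV(V_{\pi(\mu)})$ for a permutation $\pi$ of these partitions.

We claim that $\pi$ is the identity. The surjection \eqref{eq:top} is bijective for $P_r\cdot P_{r'}=P_{r+r'}$, and therefore for its summands $P_\mu\cdot P_{\mu'}$. So $\pi$ preserves tensor product multiplicities, and in particular the inclusion order on Young diagrams. For $r>m$, the row $(r)$ is the only diagram of size $r$ with at most $m$ rows whose subdiagrams form a chain. Thus $\pi$ fixes all rows. The claim follows, because the $\Sym^rV$ generate the ring of polynomial representations.

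Now let $\mu$ be any dominant weight. By the definition of $\cK$, the module $\bK(V_\mu)$ is the sum of the products $\bK(\Det^{-1})^{k}\cdot P_{\mu+(k,\dots,k)}$ over $k\geq\max(0,-\mu_m)$. Each of these is isomorphic to $\bV(V_\mu)$, by \eqref{eq:top} and Lemma \ref{l:full}. They all coincide, since $\bK(\Det^{-1})\cdot P_{(1,\dots,1)}=\bV(\bC)$.

It remains to see that the summand indexed by $V$ is odd. Let $u\in V\otimes V^*\subset\cK$ be a product of highest weight vectors. By the above and \eqref{eq:h}, the series $Y(u,z)u$ begins with a nonzero multiple of $z^{-1}$. Skew-symmetry forbids this for an even vector.
\end{proof}

\sssec{}\label{sss:A}
From now on, we fix an isomorphism of functors $\bK\simeq\bV$ preserving the vacuum vector. We give every $H$-module the parity defined by $-1_m\in H$, and use the sign rule in tensor products. Then $\bK(E)\subset\cK\otimes E$ is even. Let
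\[
A_{E,F}(z)=\pr\circ\, Y_{E,F}(z)|_{E\otimes F}
\]
be the \emph{top component} of the product. It is an $H$-endomorphism of $E\otimes F$ depending on $z$.

\begin{cor}\label{c:A}
Let $E=V_\lambda$ and $F=V_\mu$. On the $V_\nu$-isotypic component of $E\otimes F$, the map $A_{E,F}(z)$ is $z^{h_\nu-h_\lambda-h_\mu}$ times a constant automorphism. The other terms of the $\bV(V_\nu)$-isotypic component of $Y_{E,F}(z)|_{E\otimes F}$ involve higher powers of $z$ and lie in the kernel of $\pr$.
\end{cor}

\begin{proof}
The powers of $z$ are dictated by $L_0$. If the constant map were not surjective, then some nonzero $f:E\otimes F\ra V_\nu$ would kill the top of $\bK(E)\cdot\bK(F)$. This contradicts Lemma \ref{l:full}.(i), as $\bK(E)$ and $\bK(F)$ are full.
\end{proof}

\ssec{Primary fields}

\sssec{}
Let $E$ and $S$ be $H$-modules, with $E$ finite dimensional. A \emph{field of type $E$} on $S$ is an $H$-equivariant map $\eta(z):E\otimes S\ra S\zz$. A \emph{primary field of type $E$} on $\bV(S)$ is a map $\xi(z):E\otimes\bV(S)\ra\bV(S)\zz$ such that
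\[
[X[r],\xi(u,z)]=z^r\xi(Xu,z),\qquad X\in\fh,\quad u\in E.
\]
A field $\eta$ gives rise to the primary field
\[
\widehat\eta(z)=\bK(\eta(z))\circ Y_{E,S}(z).
\]
Explicitly, write $u\in E\subset\bK(E)$ as $\sum_p\Phi_p\otimes u_p\in\cK\otimes E$. Then $\widehat\eta(u,z)$ is the restriction to $\bK(S)$ of the field $\sum_pY(\Phi_p,z)\otimes\eta(u_p,z)$ on $\cK\otimes S$.

\begin{lem}\label{l:primary}
\begin{enumerate}
\item[(i)] The map $\eta\mapsto\widehat\eta$ is a bijection between fields of type $E$ on $S$ and primary fields of type $E$ on $\bV(S)$.
\item[(ii)] If $\widehat\eta_1$ and $\widehat\eta_2$ are mutually local, then $\eta_1$ and $\eta_2$ are mutually local in the super sense.
\end{enumerate}
\end{lem}

\begin{proof}
A primary field $\xi$ is determined by its top component $\pr\circ\,\xi(z)|_{E\otimes S}$. Indeed, suppose this vanishes. Moving negative modes to the left, we find $\pr\circ\,\xi(z)=0$. The coefficients of $\xi$ then span a submodule contained in the kernel of $\pr$, and such a submodule is zero by Lemma \ref{l:Weyl}. The top component of $\widehat\eta$ is $\eta(z)\circ A_{E,S}(z)$, so (i) follows from Corollary \ref{c:A}.

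For (ii), we may assume that the types $E_1$ and $E_2$ are irreducible. Let $F\subset S$ be an irreducible submodule. Let $G(z,w)$ be the top component of $Y_{E_1,E_2\otimes F}(z)Y_{E_2,F}(w)$. It takes values in $\End_H(E_1\otimes E_2\otimes F)$ and is homogeneous in $(z,w)$ on each isotypic component.

Choose $N$ so that $(z-w)^N$ kills $[\widehat\eta_1(z),\widehat\eta_2(w)]$, as well as the supercommutators of the finitely many fields $Y(\Phi_p,z)$ involved. This $N$ is independent of $F$. Then $(z-w)^NG$ is a Laurent polynomial, and taking the top component of $(z-w)^N[\widehat\eta_1(z),\widehat\eta_2(w)]=0$ gives
\[
[\eta_1(z),\eta_2(w)]\circ(z-w)^NG(z,w)=0\qquad\textrm{on }E_1\otimes E_2\otimes F,
\]
where the bracket is the supercommutator. It is now enough to show that $(z-w)^{N'}G^{-1}$ exists and is a Laurent polynomial, for some $N'$ independent of $F$.

Put $B(w)=A_{E_2,F}(w)A_{E_2,F}(1)^{-1}$. Corollary \ref{c:A} and the naturality of $Y$ give
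\[
G(z,w)=(1\otimes B(w))\Big(A_{E_1,E_2\otimes F}(z)\big(1\otimes A_{E_2,F}(1)\big)+O(w)\Big).
\]
Hence $\det G\neq0$. Since $T=L_{-1}$, the function $G$ satisfies the Knizhnik-Zamolodchikov equation
\[
\partial_wG=-G\left(\frac{C_{12}}{w-z}+\frac{C_{23}}{w}\right),\qquad C=\sum_{i,j\leq m}E_{ij}\otimes E_{ji}.
\]
It follows that, for $z\neq0$, the matrix $G$ is invertible whenever $w\neq0,z$. Moreover, the order of $G^{-1}$ along $w=z$ is an eigenvalue of $C_{12}$. These eigenvalues depend only on $E_1$ and $E_2$, as required.
\end{proof}

\section{Clifford modules and critical level modules}

In this section we prove Theorem \ref{t:Clifford}. We first express the central vectors $s_k$ through the currents $x_i$ and $y_i$.

\ssec{The column determinant modulo $\fh_-$}

\begin{lem}\label{l:cdet}
For $0\leq k\leq n$, the following congruence holds in $\bV_\crit$ modulo $\fh_-\bV_\crit$:
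\[
\frac1m\sum_{p=1}^m y_p[1-k]\,x_p[-1]\cdot1\ \equiv\ (-1)^{k-1}\frac{(n-k)!}{m!}\,s_k.
\]
\end{lem}

\begin{proof}
For $k=0$ both sides equal $-n$. For $k=1$ both are congruent to $E_{nn}[-1]$, since $s_1=1_n[-1]$.

Put $M_{ij}=\delta_{ij}\tau+E_{ij}[-1]$. One checks that $[M_{ij},M_{kl}]=[M_{kj},M_{il}]$. Consequently, the column determinant of any square submatrix of $M$ is alternating in the columns, as well as in the rows. We compute modulo the right ideal generated by $\fh_-$, which equals $\bigoplus_j\tau^j\fh_-U(\fg_-)$.

Expand \eqref{eq:cdet} along the last column. The entry $M_{nn}$ contributes $\tau^m(\tau+E_{nn}[-1])$. In the minor which multiplies $x_p[-1]$, move column $p$ to the front. Row $p$ is absent from this minor, so the only entry of that column outside $\fh_-$ is $y_p[-1]$. It is followed by the column determinant of $(M_{ij})_{i,j\neq p,n}$. The elements $E_{ij}[-r]$ with $i,j\neq p,n$ commute with $y_p[-1]$, so this last determinant may be replaced by $\tau^{m-1}$. Thus
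\[
\cdet M\equiv\tau^m(\tau+E_{nn}[-1])-\sum_py_p[-1]\,\tau^{m-1}x_p[-1].
\]
Now substitute
\[
y_p[-1]\,\tau^{m-1}=\sum_{k=2}^{n}(-1)^k\frac{(m-1)!}{(n-k)!}\,\tau^{n-k}y_p[1-k]
\]
and compare the coefficients of $\tau^{n-k}$.
\end{proof}

\ssec{Operator products}

\sssec{}\label{sss:OPE}
Let $\cA$ be a vertex superalgebra with an action of $H$, whose parity is given by $-1_m$. Then $\bK(\cA)=(\cK\otimes\cA)^H$ is a vertex algebra, and its top is $\cA$. Suppose that $\theta_i\in\cA$ and $\theta_i^*\in\cA$ transform as the standard basis of $V$ and its dual. Define vectors in the top of $\bK(\cA)$ by
\[
x_i=\theta_i,\qquad y_i=\gamma\,\theta_i^*,
\]
where $\gamma\neq0$ is a constant specified below. We write $x_i(z)$, $y_i(z)$ for vertex operators of $\bK(\cA)$, and $\theta_i(z)$, $\theta_i^*(z)$ for those of $\cA$. Put
\[
\Theta(z)=\frac1m\sum_p\theta_p^*(z)\theta_p\in\cA^H\zz .
\]

\begin{lem}\label{l:OPE}
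\begin{enumerate}
\item[(i)] All the series $x_i(z)x_j$ are regular at $z=0$ if and only if all the $\theta_i(z)\theta_j$ are. The same holds for $y$ and $\theta^*$.
\item[(ii)] The singular parts of all the $y_i(z)x_j$ have coefficients in $\bV(\cA^H)$ if and only if all the series $\theta_i^*(z)\theta_j-\delta_{ij}\Theta(z)$ are regular.
\item[(iii)] For a suitable $\gamma$, independent of $\cA$, the component of $y_i(z)x_j$ in $\bV(\cA^H)$ is
\[
\frac{(-1)^m}{m!}\,z^m\Big(\delta_{ij}+\frac zn\,(E_{ji}+\delta_{ij}1_m)[-1]+O(z^2)\Big)\Theta(z),
\]
where the omitted coefficients lie in $\fh_-U(\fh_-)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E,F\in\{V,V^*\}$, and let $\eta(z):E\otimes F\ra\cA\zz$ be the operator product of the corresponding vectors in $\cA$. Up to a power of $\gamma$, their product in $\bK(\cA)$ is $\bK(\eta(z))\circ Y_{E,F}(z)$. The module $E\otimes F$ is multiplicity free. By Corollary \ref{c:A}, the $\bV(V_\nu)$-isotypic component of this product has order $d_\nu+\ord(\eta|_{V_\nu})$ in $z$, and its leading coefficient factors through the projection $E\otimes F\ra V_\nu$. Here $d_\nu=h_\nu+m$, and \eqref{eq:h} gives the following values.
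\[
\begin{array}{c|cccc}
V_\nu&\Sym^2V,\ \Sym^2V^*&\Wedge^2V,\ \Wedge^2V^*&\mathfrak{sl}_m&\bC\\ \hline
d_\nu&-1&1&0&m
\end{array}
\]

Suppose the $\theta_i(z)\theta_j$ are regular. Then the $\theta_i(z)$ anticommute, so $\eta|_{\Sym^2V}$ vanishes at $z=0$. The table shows that the $x_i(z)x_j$ are regular. Conversely, suppose the $x_i(z)x_j$ are regular. Then $\eta$ is regular on $\Sym^2V$ and has at most a simple pole on $\Wedge^2V$. A simple pole would give the constant term of $x_i(z)x_j$ a nonzero component antisymmetric in $i$ and $j$. But this constant term is symmetric, since the $x_i(z)$ commute. The argument for $y$ is identical. This proves (i), and (ii) is the equality $d_\nu=0$ for the adjoint representation.

For (iii), choose $\gamma$ so that the leading coefficient is as stated. The next coefficient in the parentheses has the form $J_{ij}[-1]$ with $J_{ij}\in\fh$. For $X\in\fh$, we have $X[1]\,y_i(z)x_j=z\,[X,y_i](z)x_j$, and this identity already holds for $Y_{V^*,V}$. It yields $\kappa(X,J_{ij})=-X_{ij}$. Since $\kappa(X,E_{ji}+\delta_{ij}1_m)=-nX_{ij}$ and $\kappa$ is nondegenerate on $\fh$, the formula follows.
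\end{proof}

\begin{cor}\label{c:centre}
Let $\phi:\bV_\crit\ra\bK(\cA)$ be an $\hfh$-linear homomorphism of vertex algebras which sends the currents $x_i$, $y_i$ to the vectors of the same name. Then $\phi(s_k)\in\cA^H$, and the singular part of $\Theta(z)$ is
\[
\sum_{k=0}^n(-1)^{n-k}(n-k)!\,\phi(s_k)\,z^{k-n-1}.
\]
\end{cor}

\begin{proof}
The vector $\phi(s_k)$ is $\fh\bb$-invariant, so it lies in $\cA^H$ by Lemma \ref{l:Weyl}. Apply $\pr$ to the $H$-invariant series $\frac1m\sum_py_p(z)x_p$. By Lemma \ref{l:OPE}.(iii), the result is $\frac{(-1)^m}{m!}z^m\Theta(z)$. By Lemma \ref{l:cdet}, its coefficient of $z^{k-2}$ is $(-1)^{k-1}\frac{(n-k)!}{m!}\phi(s_k)$.
\end{proof}

\ssec{Proof of Theorem \ref{t:Clifford}}

\sssec{}
After integration by parts, the last relation in \eqref{eq:Clifford} becomes the operator product expansion
\begin{equation}\label{eq:OPE}
\theta_i^*(z)\theta_j(w)\sim\delta_{ij}\sum_{k=0}^n\frac{(-1)^{n-k}(n-k)!\,s_k(w)}{(z-w)^{n-k+1}}.
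\end{equation}
Let $\cB$ be the vertex superalgebra freely generated by odd vectors $\theta_i$, $\theta_i^*$ and even central vectors $s_1,\dots,s_n$, subject to \eqref{eq:OPE} and the regularity of $\theta_i(z)\theta_j$ and $\theta_i^*(z)\theta_j^*$. A Clifford module is the same as an $H$-equivariant $\cB$-module.

Apply Lemma \ref{l:OPE} to $\cA=\cB$. The products $x_i(z)x_j$ and $y_i(z)y_j$ are regular. Since $\frac{(-1)^m}{m!}z^m\Theta(z)=-nz^{-2}+s_1z^{-1}+O(1)$, we also obtain
\[
y_i(z)x_j\sim-\frac{n\,\delta_{ij}}{z^2}+\frac{\delta_{ij}(s_1-1_m[-1])-E_{ji}[-1]}{z}.
\]
Moreover, $s_1$ is central, and $x_i$, $y_i$ are primary for $\hfh$. With $E_{nn}[-1]=s_1-1_m[-1]$, these are exactly the relations of $\hfg$. We get a homomorphism
\[
\phi:\bV_\crit\ra\bK(\cB),
\]
and Corollary \ref{c:centre} shows that $\phi(s_k)=s_k$ for all $k$.

\sssec{}
Let $S$ be a Clifford module. Then $\cK\otimes\cB$ acts on $\cK\otimes S$, so $\bK(\cB)$ acts on $\bK(S)$. Through $\phi$, the space $\bK(S)=\bV(S)$ becomes an $H\bb$-integrable $\hfg$-module. The fields $x$, $y$ and $s_k$ act on it by $\widehat\theta$, $\gamma\,\widehat{\theta^*}$ and $\widehat{s_k}$.

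The functor $S\mapsto\bK(S)$ is fully faithful. Indeed, a map of $\hfg$-modules $\bK(S)\ra\bK(S')$ is induced by a unique map of $H$-modules $S\ra S'$, by Lemma \ref{l:Weyl}. Taking top components and using Corollary \ref{c:A}, we see that the latter commutes with $\theta$, $\theta^*$ and $s_k$.

\sssec{}
It remains to prove essential surjectivity. Let $M$ be an $H\bb$-integrable $\hfg$-module, and let $S$ be its top as an $\hfh$-module, so that $M=\bK(S)$. The fields $x$, $\gamma^{-1}y$ and $s_k$ on $M$ are primary and mutually local. By Lemma \ref{l:primary}, they come from mutually local fields $\theta$, $\theta^*$ and $s_k$ on $S$. These generate a vertex superalgebra $\cA$ of fields on $S$, on which $H$ acts by conjugation.

The vertex algebra $\bK(\cA)$ acts on $M$. The kernel of this action is an $\hfh$-submodule, and it does not meet the top $\cA$, by Lemma \ref{l:primary}.(i). So the action is faithful. Its image contains all the currents of $\hfg$. Therefore the action of $\bV_\crit$ on $M$ factors through a homomorphism $\bV_\crit\ra\bK(\cA)$, which sends $x_i$, $y_i$ and $s_k$ to the vectors of the same name.

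The relations of $\hfg$ and Lemma \ref{l:OPE} now show that $\theta_i(z)\theta_j$, $\theta_i^*(z)\theta_j^*$ and $\theta_i^*(z)\theta_j-\delta_{ij}\Theta(z)$ are regular. Corollary \ref{c:centre} gives \eqref{eq:OPE}. The coefficients of $s_k(z)$ are $\hfg$-endomorphisms of $M$, so on $S$ they commute with all the fields, again by taking top components. Hence $S$ is a Clifford module and $M\simeq\bK(S)$. \qed

\begin{cor}\label{c:VA}
The map $\phi:\bV_\crit\ra(\cK\otimes\cB)^H$ is an isomorphism of vertex algebras.
\end{cor}

\begin{proof}
The image of $\phi$ corresponds to a Clifford submodule of $\cB$ containing the vacuum, so $\phi$ is onto. Write $\bV_\crit=\bK(S)$. The fields $\theta$, $\theta^*$ and $s_k$ are regular on the vacuum vector of $S$, because $A_{E,\bC}(z)$ is constant. This vector therefore defines a map of Clifford modules $\cB\ra S$. Applying $\bK$, we obtain a left inverse to $\phi$.
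\end{proof}

\section{Fock modules and the conductor}

In this section, we fix an oper $\chi$, with operator $D$ and connection $\sigma$. We write $O=\bC\bb$ and $a=a(\sigma)$.

\ssec{Proof of Corollary \ref{c:fibre}}

\sssec{}
Write $D=\sum_ib_i(t)\partial_t^i$ and put $e=\max_i(i-\ord b_i)$. By Malgrange's formula \cite{Mal}, we have $e=n+\Irr(\sigma)$. Thus
\[
a=e-\dim\ker D.
\]
Note that $D(t^k)=p(k)t^{k-e}+\cdots$, where $p$ is a nonzero polynomial and the dots denote higher powers of $t$. The same holds for $D^*$, with the same $e$. It follows that for $k\gg0$, both $D$ and $D^*$ map $t^kO$ bijectively onto $t^{k-e}O$.

Consider the spaces
\[
W=\bC\pp/\ker D,\qquad W'=\bC\pp/\ker D^*.
\]
The pairing $(f,g)\mapsto\Res g\,Df\,dt$ between them is nondegenerate. For $k\gg0$, the annihilator of the image of $t^kO$ in either space is the image of $t^{e-k}O$ in the other. By a \emph{lattice} we mean a subspace lying between the images of $t^kO$ and $t^{-k}O$ for some $k$. Then $\Lambda\mapsto\Lambda^\perp$ is a bijection between lattices in $W$ and lattices in $W'$.

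\sssec{}
Let $\mathrm{Cl}$ be the Clifford algebra of $V\otimes W\oplus V^*\otimes W'$ defined by \eqref{eq:Clifford}. For a lattice $\Lambda\subset W$, we have the Fock module
\begin{equation}\label{eq:Fock}
\Sigma=\Wedge\big(V\otimes W/\Lambda\ \oplus\ V^*\otimes W'/\Lambda^\perp\big)\cdot v_\Lambda,
\end{equation}
where $v_\Lambda$ is killed by all $\theta_i(\Lambda)$ and $\theta_i^*(\Lambda^\perp)$. Every smooth $\mathrm{Cl}$-module is the tensor product of $\Sigma$ with its space of vectors killed by these operators. Indeed, it is the union of the subspaces killed by all $\theta_i(t^kO)$ and $\theta_i^*(t^kO)$. For $k\gg0$, these subspaces are modules over nondegenerate Clifford algebras of even finite rank, which are matrix algebras.

In particular, $\Sigma$ is irreducible and independent of $\Lambda$, and it contains a vector $v_\Lambda$, unique up to a scalar, for every lattice $\Lambda$. Formula \eqref{eq:Fock} provides a compatible action of $H$ on $\Sigma$, which we are free to twist by a power of the determinant.

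Choose complements to $\ker D$ and $\ker D^*$ in $\bC\pp$ containing $t^kO$ for $k\gg0$. The algebra defined by \eqref{eq:Clifford} then becomes the super tensor product $\Wedge_\sigma\otimes\mathrm{Cl}$. Hence $X\mapsto X\otimes\Sigma$ is an equivalence from $H$-equivariant $\Wedge_\sigma$-modules to Clifford modules on which the $s_k(z)$ act through $\chi$. By Theorem \ref{t:Clifford}, the functor
\begin{equation}\label{eq:functor}
X\mapsto\bK(X\otimes\Sigma)
\end{equation}
is the required equivalence. \qed

\ssec{Levels of the irreducible modules}

\sssec{}
The group $H$ acts on $v_\Lambda$ by a character $\Det^{q(\Lambda)}$. If $\Lambda'=\Lambda\oplus\bC f$, we may take $v_{\Lambda'}=\theta_1(f)\cdots\theta_m(f)v_\Lambda$, so that $q(\Lambda')=q(\Lambda)+1$.

Let $\Lambda_r\subset W$ be the image of $t^{-r}O$, and let $\Lambda^r\subset W$ be the annihilator of the image of $t^{-r}O$ in $W'$. For $v\in\Sigma$, we have
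\[
\theta_i(z)v=O(z^r)\iff\theta_i(\Lambda_r)v=0,\qquad
\theta_i^*(z)v=O(z^r)\iff\theta_i^*((\Lambda^r)^\perp)v=0.
\]
Normalize the action of $H$ on $\Sigma$ so that $q(\Lambda_r)=r$ for $r\gg0$. Then $q(\Lambda_r)=r+\dim\ker D$ for $r\ll0$. For $r\gg0$ we have $\Lambda^r=\Lambda_{-r-e}$, and therefore $q(\Lambda^r)=-r-a$. In both families, consecutive lattices differ by at most one dimension. We conclude that
\begin{equation}\label{eq:charge}
q(\Lambda_r)\geq r\quad\textrm{and}\quad q(\Lambda^r)\leq-r-a\qquad\textrm{for all $r$, with equality for $r\gg0$.}
\end{equation}

\sssec{}
The irreducible $H$-equivariant $\Wedge_\sigma$-modules are the $V_\mu$, with the generators of $\Wedge_\sigma$ acting by zero. So the irreducible $H\bb$-integrable objects of $\cC_\chi$ are the modules
\[
M_\mu=\bK(V_\mu\otimes\Sigma).
\]

\begin{prop}\label{p:level}
Let $j$ be an integer.
\begin{enumerate}
\item[(i)] The algebra $t^j\fu\bb$ acts locally nilpotently on $M_\mu$ if and only if $j\geq\mu_1$.
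\item[(ii)] The algebra $t^j\fu^-\bb$ acts locally nilpotently on $M_\mu$ if and only if $j\geq a-\mu_m$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F\simeq V_\nu$ be an $H$-submodule of $V_\mu\otimes\Sigma$, and let $\epsilon_i$ be the weights of $V$. By \eqref{eq:h}, the exponent of $z$ in $A_{V,F}(z)$ on the summand $V_{\nu+\epsilon_i}$ is $i-1-\nu_i$. The exponent in $A_{V^*,F}(z)$ on $V_{\nu-\epsilon_i}$ is $\nu_i+m-i$. The smallest exponents are thus $-\nu_1$ and $\nu_m$, and they occur on the products of highest weight vectors.

We first prove sufficiency. Take $F=V_\mu\otimes v_{\Lambda_r}$ with $r\gg0$. Then $\nu_1=\mu_1+r$ and $\theta_i(z)F=O(z^r)$. Corollary \ref{c:A} gives $x_i(z)F=O(z^{-\mu_1})$; that is, $t^{\mu_1}\fu\bb$ kills $F$. Next take $F=V_\mu\otimes v_{\Lambda^r}$ with $r\gg0$. Then $\nu_m=\mu_m-r-a$ and $\theta_i^*(z)F=O(z^r)$. Hence $y_i(z)F=O(z^{\mu_m-a})$; that is, $t^{a-\mu_m}\fu^-\bb$ kills $F$. In both cases $F$ generates the irreducible module $M_\mu$. The subalgebra in question is abelian and consists of $\mathrm{ad}$-nilpotent elements. So it acts locally nilpotently on the whole smooth module $M_\mu$.

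Now suppose that $t^j\fu\bb$ acts locally nilpotently. Its invariants form a nonzero $H\bb$-module. They therefore contain an $H$-highest weight vector $v\in V_\mu\otimes\Sigma$, say of weight $\nu$. We have $x_1(z)v=O(z^{-j})$, and taking the top component gives $\theta_1(z)v=O(z^{\nu_1-j})$.

Expand $v$ in a weight basis of $V_\mu$, and let $w\in\Sigma$ be the coefficient of the highest weight vector. Then $w\neq0$, because $v$ is a highest weight vector. Moreover, $w$ has weight $\nu-\mu$ and is killed by $\theta_1(\Lambda)$, where $\Lambda=\Lambda_{\nu_1-j}$. In the presentation \eqref{eq:Fock}, this means that $w$ involves none of the generators $\theta_1^*(g)$. Looking at the first coordinate of its weight and using \eqref{eq:charge}, we find
\[
\nu_1-\mu_1\geq q(\Lambda_{\nu_1-j})\geq\nu_1-j.
\]
Thus $j\geq\mu_1$.

If $t^j\fu^-\bb$ acts locally nilpotently, choose $v$ and $w$ in the same way. This time $y_m(z)v=O(z^{-j})$ gives $\theta_m^*(z)w=O(z^{-j-\nu_m})$. So in the presentation \eqref{eq:Fock} with $\Lambda=\Lambda^{-j-\nu_m}$, the vector $w$ involves none of the generators $\theta_m(f)$. The last coordinate of its weight satisfies
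\[
\nu_m-\mu_m\leq q(\Lambda^{-j-\nu_m})\leq j+\nu_m-a.
\]
Thus $j\geq a-\mu_m$.
\end{proof}

\ssec{Proof of Theorem \ref{t:main}}

\sssec{}
We need the following criterion for integrability.

\begin{lem}\label{l:integrable}
An $H\bb$-integrable module $M\in\cC_\chi$ is $K_c$-integrable if and only if $\fu\bb$ and $t^c\fu^-\bb$ act on it locally nilpotently.
\end{lem}

\begin{proof}
Necessity is clear. For the converse, write the Lie algebra of $K_c$ as
\[
\fk_c=t^c\fu^-\bb\ \oplus\ \fh\bb\ \oplus\ t^cO\cdot1_n\ \oplus\ \fu\bb .
\]
The third summand acts by scalars, and the others act locally finitely. By the PBW Theorem, every vector generates a finite dimensional $\fk_c$-module $M'$. For $k\geq\max(c,1)$, we have
\[
1_n[k]=1_m[k]+E_{11}[k]-[x_1[0],y_1[k]].
\]
The right side has trace zero on $M'$, so the scalar $1_n[k]$ vanishes. The Lie algebra of the pro-unipotent radical of $K_c$ is thus spanned by elements acting nilpotently on $M'$. By Lie's Theorem, all of it acts nilpotently.

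If $c>0$, the Levi factor of $K_c$ is $H$, and we are done. If $c=0$, the Levi factor is $\GL_n$. In this case $1_n$ acts by a scalar and $E_{nn}=E_{11}-[x_1,y_1]$ has integer eigenvalues on $M'$. So the action of $\gl_n$ integrates as well.
\end{proof}

\sssec{}
Let $X$ be an $H$-equivariant $\Wedge_\sigma$-module. The powers of the augmentation ideal of $\Wedge_\sigma$ give a finite filtration of $X$ with semisimple quotients. Hence $\bK(X\otimes\Sigma)$ has a finite filtration whose quotients are direct sums of modules $M_\mu$. The weights $\mu$ which occur are exactly those of the $H$-constituents of $X$.

Local nilpotence is preserved under subquotients, direct sums and extensions. By Lemma \ref{l:integrable} and Proposition \ref{p:level}, the module $\bK(X\otimes\Sigma)$ is therefore $K_c$-integrable if and only if all these $\mu$ satisfy $0\geq\mu_1$ and $c\geq a-\mu_m$. This is condition \eqref{eq:window}. Since $H\bb\subset K_c$, the functor \eqref{eq:functor} restricts to the equivalence asserted in Part (iii).

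There are no weights satisfying \eqref{eq:window} if $c<a$, and there are $\binom{c-a+n-1}{n-1}$ of them if $c\geq a$. This proves Part (i) and completes Part (iii). If $c=a$, the only such weight is $\mu=0$. Then $H$ acts trivially on $X$, which forces the generators of $\Wedge_\sigma$ to act by zero. So $X$ is just a vector space, and Part (ii) follows. The newform is the module $M_0=\bK(\Sigma)$. \qed

\end{document}
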